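\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{thm}{Theorem}[section]
\numberwithin{equation}{section}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{exa}[thm]{Example}
\newtheorem{theorem}{Theorem}

\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\vep}{\varepsilon}
\newcommand{\ind}{{\bf 1}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\vol}{{\rm Vol}}
\newcommand{\Capm}{{\rm Cap}_{\omega,m}}
\newcommand{\EcXo}{\mathcal{E}(X,\omega,m)}

\begin{document}
\title[Regularity of degenerate complex Hessian equations]{A monotonicity formula and the regularity of degenerate complex Hessian equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

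\begin{abstract}
We study the complex $m$-Hessian equation with density $f$ on a compact K\"ahler manifold of dimension $n$, for $2\le m<n$. When $f\in L^p$ for some $p>1$, we prove that the solution is H\"older continuous if and only if $\int_{B(x,r)}f=O(r^{2n-2m+\vep})$ for some $\vep>0$. The solution is continuous as soon as $\int_{B(x,r)}f\log^K(e+f)=O(r^{2n-2m})$ with $K=6n^2$, and the same condition with $K=0$ is necessary for boundedness. The main tool is a monotonicity formula. It shows that bounded maximal $m$-subharmonic functions are plurisubharmonic up to an error in a scale invariant Morrey space.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Throughout, $(X,\omega)$ is a connected compact K\"ahler manifold of dimension $n$ and of volume $\int_X\omega^n=1$, and $m$ is an integer with $2\le m<n$. We put $dd^c=i\partial\bar\partial$, and write $d(x,y)$ for the distance and $B(x,r)$ for geodesic balls. We consider the equation
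\begin{equation}\label{eq: main}
H_m(u):=(\omega+dd^cu)^m\wedge\omega^{n-m}=f\omega^n,\qquad f\ge0,\quad \int_Xf\omega^n=1.
\end{equation}

For smooth positive $f$ it has a smooth solution, by the work of Hou, Ma and Wu \cite{HMW10} and of Dinew and Ko{\l}odziej \cite{DK17}. Lu and Nguyen \cite{LN15} developed the potential theory of $H_m$ and solved \eqref{eq: main} for every $f$ in the class $\EcXo$ of functions with full Hessian mass. This solution is unique up to a constant \cite{DL15}, and we call it \emph{the} solution. The question is then for which $f$ it is bounded, continuous or H\"older continuous.

The two excluded values of $m$ suggest different answers. For $m=1$ the equation is linear, and what matters is the mass of $f$ on small balls. For $m=n$ what matters is integrability. Ko{\l}odziej proved that the solution is continuous if $f\log^K(e+f)$ is integrable for some $K>n$ \cite{Kol98}, and H\"older continuous if $f\in L^p$ for some $p>1$ \cite{Kol08}.

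In between, the basic result is the continuity of the solution for $f\in L^p$ with $p>n/m$, due to Dinew and Ko{\l}odziej \cite{DK14}. In the same range, Cheng and Xu \cite{CX22} obtained H\"older continuity under a curvature assumption. The proof in \cite{DK14} rests on a comparison with a Monge--Amp\`ere equation, and so does the later approach of Guo, Phong and Tong \cite{GPT23}. Both require $f^{n/m}$ to be integrable. Because of point singularities such as $|z|^{-2m}$, the exponent $n/m$ cannot be lowered. Yet the hypothesis is far from necessary: it excludes the density $|s|^{-2a}$ along a smooth divisor $\{s=0\}$ as soon as $a\ge m/n$. There are also criteria which ask that $f\omega^n$ be dominated by the Hessian capacity, see for instance \cite{CZ20}, but this domination is hard to check. The integrability of general $m$-subharmonic functions is by now understood, as B{\l}ocki's conjecture \cite{Bl05} has been proved in \cite{OI26}.

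For \emph{real} Hessian equations, Labutin \cite{Lab02} showed that the mass on balls decides the question, through Wolff potential estimates like those of Kilpel\"ainen and Mal\'y \cite{KM94}. Such estimates go together with a Harnack inequality for the homogeneous equation. In the complex setting that inequality fails, as the solutions $\max(\log|z_1|,-k)$ show. Ball conditions fail too. The density $|z_1|^{-2}(\log|z_1|)^{-2}$ has mass $O(r^{2n-2})$ on balls of radius $r$. But $\log|z_1|$ is not integrable against it, so it is not the Hessian measure of a bounded function.

Our first result confines the failure of Harnack's inequality to sets of almost exponentially small volume. We write $\B(x,r)$ for Euclidean balls in $\C^n$, $\B_r=\B(0,r)$ and $\B=\B_1$.

\begin{theorem}\label{theorem: maximal}
Let $\omega$ be a K\"ahler metric near $\overline\B$, and let $h\in\Cc(\overline\B)$ be $m$-subharmonic with respect to $\omega$, with
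$$(dd^ch)^m\wedge\omega^{n-m}=0,\qquad -1\le h\le0,\qquad \kappa:=\int_\B(-h)\,\omega^n>0.$$
\begin{enumerate}[(i)]
\item There is a function $\nu\ge0$ in $L^{m+1}(\B_{3/4})$ such that $dd^ch\ge-\nu\omega$ and
$$\int_{\B(x,r)}\nu^{m+1}\omega^n\le C\kappa\,r^{2n-2m-2}\qquad(|x|\le 1/2,\ r\le 1/4).$$
\item For every $t>0$,
$$\vol\big(\overline{\B}_{1/2}\cap\{h<-t\}\big)\le C\exp\big(-c\,t^{1/2}\kappa^{-1/(2m+2)}\big).$$
\end{enumerate}
The constants $c,C>0$ depend only on $n$, a positive lower bound for $\omega$, and the $\Cc^1$ norm of $\omega$.
\end{theorem}

Nothing like (ii) holds for arbitrary $m$-subharmonic functions, which can have polynomial poles. The proof looks one degree \emph{above} the equation. For a solution of the homogeneous equation, $-(dd^ch)^{m+1}\wedge\omega^{n-m-1}$ is nonnegative and controls the negative eigenvalues of $dd^ch$. We show that it obeys a monotonicity formula like Lelong's, although $-(dd^ch)^{m+1}$ need not be a positive form.

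Applying Theorem \ref{theorem: maximal} at all scales gives a lower bound for the Hessian capacity which involves both diameters and volumes. For a Borel set $G\subset X$ of positive volume put $L(G):=\log(e/\vol(G))\ge1$.

\begin{theorem}\label{theorem: capacity}
Let $N=5n^2$. There is $C=C(X,\omega)$ such that, for every compact set $E\subset X$ and every $M>\Capm(E)$, one can cover $E$ by countably many Borel sets $G_i$ of positive volume with
$$\sum_i(\diam G_i)^{2n-2m}\,L(G_i)^{-N}\le CM.$$
\end{theorem}

This contains the inequality $\vol\le C\,\Capm^{\,\tau}$, $1\le\tau<n/(n-m)$, of \cite{DK14}. It leads to our main results.

\begin{theorem}\label{theorem: continuous}
Let $K=6n^2$, and assume that
\begin{equation}\label{eq: orlicz}
\int_{B(x,r)}f\log^K(e+f)\,\omega^n\le A_0\,r^{2n-2m}\qquad\text{for all }x\in X,\ r>0.
\end{equation}
Then the solution of \eqref{eq: main} is continuous, and its oscillation is bounded in terms of $X,\omega,A_0$. Conversely, if the solution is bounded, then \eqref{eq: orlicz} holds with $K=0$.
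\end{theorem}

\begin{theorem}\label{theorem: holder}
Assume that $f\in L^p(X)$ for some $p>1$. The solution of \eqref{eq: main} is H\"older continuous if and only if there are $A_0,\vep>0$ such that
\begin{equation}\label{eq: morrey}
\int_{B(x,r)}f\,\omega^n\le A_0\,r^{2n-2m+\vep}\qquad\text{for all }x\in X,\ r>0.
\end{equation}
\end{theorem}

If $p>n/m$, both \eqref{eq: orlicz} and \eqref{eq: morrey} follow from H\"older's inequality. The point of Theorem \ref{theorem: holder} is the range $1<p\le n/m$, where, as far as we know, no criterion for boundedness in terms of balls was available. If one puts $m=n$, then \eqref{eq: orlicz} is an Orlicz condition and \eqref{eq: morrey} is automatic, so the two statements take the form of Ko{\l}odziej's theorems. For densities $e^{-\psi}$ with $\psi$ quasi-plurisubharmonic we obtain an exact criterion for boundedness (Corollary \ref{cor: klt}).

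\section{Preliminaries}
This section fixes the notation and lists the known results that we use. Integrals of functions are taken against $\omega^n$. The letters $c,C$ denote positive constants which may change from line to line.

\subsection{$m$-Subharmonic functions and Newton tensors}
For a Hermitian endomorphism $A$ with eigenvalues $\lambda_1\ge\dots\ge\lambda_n$, let $|A|$ be its operator norm and $\sigma_k$ the $k$-th elementary symmetric function of the $\lambda_i$. The Newton tensors of $A$ are defined by
\begin{equation}\label{eq: newton}
T_0=I,\qquad T_k=\sigma_kI-AT_{k-1}.
\end{equation}
In an eigenbasis of $A$, $T_k$ is diagonal with entries $\sigma_k(\lambda|i)$, where $\lambda|i$ means that $\lambda_i$ is omitted. Thus $\tr T_k=(n-k)\sigma_k$, $\tr(AT_k)=(k+1)\sigma_{k+1}$ and $T_n=0$.

The G{\aa}rding cone $\Gamma_m=\{\sigma_1>0,\dots,\sigma_m>0\}$ is convex and contains the positive endomorphisms. On $\overline\Gamma_m$ one has $T_k\ge0$ for $k\le m-1$. One also has $|A|\le\sigma_1$ there, since $\sum\lambda_i^2=\sigma_1^2-2\sigma_2$ and $m\ge2$.

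We identify real $(1,1)$-forms with Hermitian endomorphisms by means of $\omega$, and call a form $m$-positive if it lies in $\overline\Gamma_m$. The product of $m-1$ such forms with $\omega^{n-m}$ is a positive form. We write $\nabla^2h$ for the endomorphism attached to $dd^ch$, and $\Delta h=\tr\nabla^2h$. A smooth function $h$ is $m$-subharmonic ($m$-sh) if $\nabla^2h\in\overline\Gamma_m$. For non-smooth functions we refer to \cite{Bl05,LN15}.

Let $h$ be smooth, and form $\sigma_k,T_k$ from $A=\nabla^2h$. For $k<n$, $\tr(T_k\nabla^2\eta)\,\omega^n$ is a constant multiple of $dd^c\eta\wedge(dd^ch)^k\wedge\omega^{n-k-1}$. As $\omega$ is closed, Stokes' theorem gives for every test function $\eta$ and $0\le k\le n$
\begin{equation}\label{eq: stokes}
\int\tr(T_k\nabla^2\eta)=0,\qquad (k+1)\int\eta\,\sigma_{k+1}=\int h\,\tr(T_k\nabla^2\eta).
\end{equation}
This is the K\"ahler version of the divergence structure used by Reilly \cite{Rei73}.

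\subsection{The local Dirichlet problem}\label{sect: local}
Let $B$ be a Euclidean ball and $\omega$ a K\"ahler metric near $\overline B$. Put $H_m^0(v)=(dd^cv)^m\wedge\omega^{n-m}$. We use two facts, for which see \cite{Pl13,GN18,CP22}.
\begin{enumerate}[(a)]
\item If $F>0$ is smooth on $\overline B$ and $g$ is smooth on $\partial B$, there is $w\in\Cc^\infty(\overline B)$ with $\nabla^2w\in\Gamma_m$, $H_m^0(w)=F\omega^n$, and $w=g$ on $\partial B$.
\item If $v,w\in\Cc(\overline B)$ are $m$-sh, $v\le w$ on $\partial B$ and $H_m^0(v)\ge H_m^0(w)$, then $v\le w$. Moreover $H_m^0(v+w)\ge H_m^0(v)+H_m^0(w)$ for all continuous $m$-sh $v,w$.
\end{enumerate}
Given $g\in\Cc(\partial B)$, solve (a) with a small constant $F$ and smooth boundary values increasing uniformly to $g$. By (b), these solutions converge uniformly, as $F\to0$, to the unique $m$-sh function $h\in\Cc(\overline B)$ with $H_m^0(h)=0$ and boundary values $g$, and they lie below $h$. We call $h$ the \emph{maximal} function with boundary values $g$.

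The following inequality is due to B{\l}ocki \cite{Bl93} when $m=n$.

\begin{lem}\label{lem: blocki}
If $v,w\in\Cc^\infty(\overline B)$ are $m$-sh and $w=0$ on $\partial B$, then
$$\int_B(-w)^mH_m^0(v)\le m!\,(\osc_{\overline B}v)^m\int_BH_m^0(w).$$
\end{lem}
\begin{proof}
We may assume $\max v=0$. For $1\le k\le m$ put $T=(dd^cv)^{k-1}\wedge(dd^cw)^{m-k}\wedge\omega^{n-m}$. Two integrations by parts give
$$\int_B(-w)^kdd^cv\wedge T=k\int_{\partial B}v(-w)^{k-1}d^cw\wedge T+k\int_B(-v)\,d\big((-w)^{k-1}d^cw\big)\wedge T.$$
The boundary term is nonpositive. Since $dw\wedge d^cw\wedge T\ge0$, the last term is at most $k\,\osc v\int_B(-w)^{k-1}dd^cw\wedge T$. Apply this for $k=m,\dots,1$.
\end{proof}

\subsection{$(\omega,m)$-Subharmonic functions and capacity}
A function $u$ on $X$ is $(\omega,m)$-sh if $u+\rho$ is $m$-sh for each local potential $\rho$ of $\omega$. For bounded $u$ one has $H_m(u)=H_m^0(u+\rho)$. The capacity of a Borel set is
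$$\Capm(E)=\sup\Big\{\int_EH_m(v)\ \Big|\ v\text{ is $(\omega,m)$-sh},\ -1\le v\le0\Big\}.$$
In particular $\vol\le\Capm\le1$. Items (c)--(e) below are proved in \cite{LN15}.
\begin{enumerate}[(a)]
\setcounter{enumi}{2}
\item Every $(\omega,m)$-sh function is a decreasing limit of smooth ones, and $H_m$ is weakly continuous along decreasing sequences with bounded limit.
\item If $\phi$ is smooth, the largest $(\omega,m)$-sh function $P(\phi)$ below $\phi$ is continuous, and $H_m(P(\phi))\le\ind_{\{P(\phi)=\phi\}}H_m(\phi)$.
\item $\Capm$ is outer regular, and $\int_{\{u<v\}}H_m(v)\le\int_{\{u<v\}}H_m(u)$ for $u,v\in\EcXo$. This class contains the bounded $(\omega,m)$-sh functions.
\item If $\sup_Xu=0$, then $\Capm(u<-s)\le C/s$ with $C=C(X,\omega)$ \cite{Lu13}.
\item If smooth positive probability densities converge in $L^p$, $p>n/m$, the corresponding smooth solutions of \eqref{eq: main}, suitably normalized, converge uniformly to the solution for the limit density \cite{DK14,DK17}.
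\end{enumerate}

\section{Maximal $m$-subharmonic functions}
We now prove Theorem \ref{theorem: maximal}. Fix $\Lambda\ge1$ such that $\Lambda^{-1}dd^c|z|^2\le\omega\le\Lambda\,dd^c|z|^2$ on $\B$, and such that the coefficients of $\omega$ have $\Cc^1$ norm at most $\Lambda$. All constants in this section depend only on $n$ and $\Lambda$.

\subsection{A monotonicity formula}
The next lemma is the computation behind Lelong's monotonicity formula, written for an abstract tensor. We shall apply it twice.

\begin{lem}\label{lem: monotone}
Let $1\le q\le n$. Let $S,R$ be continuous fields of Hermitian endomorphisms on $\B$, and let $b\ge0$ be a continuous function with
$$|S|\le\tr S,\qquad S\ge-bI,\qquad |R|\le b.$$
Assume that $T=S-\frac1q(\tr S)I+R$ satisfies $\int\tr(T\nabla^2\eta)=0$ for every test function $\eta$. Then, for $|x|\le1/2$ and $0<r\le1/4$,
$$r^{2q-2n}\int_{\B(x,r)}\tr S\le C\int_{\B_{3/4}}\tr S+C\int_r^{1/4}s^{2q-2n-1}\Big(\int_{\B(x,s)}b\Big)ds.$$
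\end{lem}
\begin{proof}
Take affine coordinates $\xi$ centered at $x$ in which $\omega=dd^c|\xi|^2+O(|\xi|)$. Then $\Lambda^{-1/2}|z-x|\le|\xi|\le\Lambda^{1/2}|z-x|$. Fix a smooth nonincreasing function $\chi$, equal to $1$ on $(-\infty,1/4]$ and to $0$ on $[1,\infty)$. For $0<s\le s_1:=\Lambda^{-1/2}/4$ put
$$\psi=\chi(|\xi|^2/s^2),\qquad \tilde\psi=-\frac{|\xi|^2}{s^2}\chi'(|\xi|^2/s^2)\ge0,\qquad J(s)=\int\psi\,\tr S.$$
Then $sJ'(s)=2\int\tilde\psi\,\tr S\ge0$. The test function $\eta=-\int_{|\xi|^2}^\infty\chi(t/s^2)\,dt$ satisfies
$$\nabla^2\eta=\psi I-\tilde\psi\,\Pi+O(s)(\psi+\tilde\psi),$$
where $\Pi$ is the orthogonal projection onto the complex line spanned by the gradient of $|\xi|^2$. Using $|S|\le\tr S$, the identity $q\int\tr(T\nabla^2\eta)=0$ becomes
$$\tfrac12sJ'=(n-q)J+q\int\tilde\psi\,\tr(S\Pi)-q\int\tr(R\nabla^2\eta)+O(s)(J+sJ').$$
Now $\tr(S\Pi)\ge-b$, and $\tilde\psi$ and $\nabla^2\eta$ are bounded and supported in $\{|\xi|\le s\}$. Hence
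$$(1+Cs)\,sJ'\ge(2n-2q-Cs)J-C\int_{\{|\xi|<s\}}b.$$
With a larger $C$ this gives
$$\frac{d}{ds}\big(e^{Cs}s^{2q-2n}J(s)\big)\ge-Cs^{2q-2n-1}\int_{\B(x,\Lambda^{1/2}s)}b.$$
If $2\Lambda^{1/2}r\le s_1$, integrate from $2\Lambda^{1/2}r$ to $s_1$, and note that $J(2\Lambda^{1/2}r)\ge\int_{\B(x,r)}\tr S$. Otherwise $r$ is bounded below and there is nothing to prove.
\end{proof}

The following algebraic fact is the key observation. When $\sigma_m=0$, the tensor $T_{m+1}$ has exactly the shape required in Lemma \ref{lem: monotone}, with $q=m+1$ and $S\ge0$.

\begin{lem}\label{lem: algebra}
Let $A\in\Gamma_m$, $S=A^2T_{m-1}$ and $\nu=\max(0,-\lambda_n)$. Then $S\ge0$, and
\begin{gather}
\nu^{m+1}\le\tr S=\sigma_1\sigma_m-(m+1)\sigma_{m+1},\label{eq: trace}\\
T_{m+1}=S-\frac{\tr S}{m+1}I+\sigma_m\Big(\frac{\sigma_1}{m+1}I-A\Big).\label{eq: tensor}
\end{gather}
\end{lem}
\begin{proof}
The eigenvalues of $S$ are $\lambda_i^2\sigma_{m-1}(\lambda|i)\ge0$. By \eqref{eq: newton}, $AT_m=\sigma_mA-S$. Taking traces gives the equality in \eqref{eq: trace}, and then $T_{m+1}=\sigma_{m+1}I-AT_m$ gives \eqref{eq: tensor}. If $\nu>0$, then
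$$0<\sigma_k=\sigma_k(\lambda|n)-\nu\,\sigma_{k-1}(\lambda|n)\qquad(1\le k\le m-1).$$
By induction $\sigma_{m-1}(\lambda|n)\ge\nu^{m-1}$. So the last eigenvalue of $S$ is at least $\nu^{m+1}$.
\end{proof}

The quantity $\tr S$ has degree $m+1$, so it is beyond the reach of the Chern--Levine--Nirenberg inequalities. The equation allows us to bound it nevertheless.

\begin{lem}\label{lem: energy}
Let $h$ be smooth on $\B$, with $-2\le h\le0$, $A=\nabla^2h\in\Gamma_m$ and $\sigma_m$ equal to a constant $\delta$. Then, with $S$ as above,
$$\int_{\B_{7/8}}\sigma_1+\int_{\B_{3/4}}\tr S\le C\int_\B(-h).$$
\end{lem}
\begin{proof}
For a cut-off function $\zeta\ge0$ and $1\le k\le m-1$, \eqref{eq: stokes} and $T_{k-1}\ge0$ give
$$\frac12\int\zeta(-h)\sigma_k\le\int\zeta\sigma_k\le C\int_{{\rm supp}\,\zeta}(-h)\sigma_{k-1}.$$
With nested cut-offs we get $\int_{\B_{7/8}}(\sigma_1+h^2\sigma_{m-1})\le C\int_\B(-h)$.

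Next let $\zeta$ be supported in $\B_{7/8}$ and equal to $1$ on $\B_{3/4}$. Put $\eta=\zeta^4$, so that $|\nabla^2\eta|\le C\zeta^2$. By \eqref{eq: trace}, \eqref{eq: stokes} and \eqref{eq: newton},
$$\int\eta\,\tr S=\int h\,\tr\big((\delta I-T_m)\nabla^2\eta\big)=\int h\,\tr(AT_{m-1}\nabla^2\eta).$$
The Cauchy--Schwarz inequality gives $\sum_i|\lambda_i|\sigma_{m-1}(\lambda|i)\le(\tr S)^{1/2}(\tr T_{m-1})^{1/2}$. Therefore
$$\int\zeta^4\tr S\le C\Big(\int\zeta^4\tr S\Big)^{1/2}\Big(\int_{\B_{7/8}}h^2\sigma_{m-1}\Big)^{1/2},$$
and the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{theorem: maximal}}
By Section \ref{sect: local}, $h$ is the uniform limit as $\delta\to0$ of smooth functions $-2\le h_\delta\le0$ with $\nabla^2h_\delta\in\Gamma_m$ and $\sigma_m(\nabla^2h_\delta)=\delta$. Let $S_\delta$ and $\nu_\delta$ be given by Lemma \ref{lem: algebra}. By Lemma \ref{lem: energy}, for small $\delta$,
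\begin{equation}\label{eq: bounds}
\int_{\B_{7/8}}\Delta h_\delta+\int_{\B_{3/4}}\tr S_\delta\le C\kappa.
\end{equation}
Fix $|x|\le1/2$ and $0<r\le1/4$.

\medbreak\noindent{\bf Step 1}: The negative part of the Hessian.
By \eqref{eq: stokes} and \eqref{eq: tensor}, Lemma \ref{lem: monotone} applies with $q=m+1$, $T=T_{m+1}$, $S=S_\delta$ and $b=2\delta\,\Delta h_\delta$. By \eqref{eq: bounds}, the term containing $b$ tends to $0$ with $\delta$. Using \eqref{eq: trace} we get
$$\limsup_{\delta\to0}\int_{\B(x,r)}\nu_\delta^{m+1}\le C\kappa\,r^{2n-2m-2}.$$
The $\nu_\delta$ are bounded in $L^{m+1}(\B_{3/4})$, so along a subsequence they converge weakly to some $\nu$. Since $dd^ch_\delta\ge-\nu_\delta\omega$, this function satisfies (i).

\medbreak\noindent{\bf Step 2}: The Riesz mass.
Put $\vep=\kappa^{1/(m+1)}$, and note that $\kappa\le C\vep$. By (i) and H\"older's inequality, $\int_{\B(x,s)}\nu\le C\vep s^{2n-2}$ for $s\le1/4$. We apply Lemma \ref{lem: monotone} again, now with $q=1$, $T=-T_1$, $S=\nabla^2h_\delta$, $R=0$ and $b=\nu_\delta$. Letting $\delta\to0$, we find that the positive measure $\mu_h=\Delta h\,\omega^n$ satisfies
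\begin{equation}\label{eq: riesz mass}
\mu_h(\B(x,r))\le C\vep\,r^{2n-2}\log(1/r),\qquad \mu_h(\B_{7/8})\le C\kappa.
\end{equation}

\medbreak\noindent{\bf Step 3}: Sublevel sets.
Write the Riesz decomposition of $h$ on $\B_{7/8}$ for the Laplacian of $\omega$. The Green function is at most $C|x-y|^{2-2n}$. The harmonic part lies between $h$ and $0$, so it is at least $-C\kappa$ on $\overline\B_{1/2}$. Hence
$$-h(x)\le C\kappa+C\int_{\B(x,1/4)}|x-y|^{2-2n}d\mu_h(y).$$
Let $\ell\ge2$. Summing \eqref{eq: riesz mass} over dyadic annuli shows that the region $|x-y|\ge e^{-\ell}$ contributes at most $C\vep\ell^2$. The contribution of the region $|x-y|<e^{-\ell}$ is a function of $x$ whose integral over $\B_{1/2}$ is at most $C\kappa e^{-2\ell}$. It therefore exceeds $\vep$ only on a set of volume at most $Ce^{-2\ell}$. Thus
$$\vol\big(\overline\B_{1/2}\cap\{h<-C\vep\ell^2\}\big)\le Ce^{-2\ell}.$$
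This is (ii) for $t\ge4C\vep$, and for smaller $t$ the inequality is trivial. \qed

\section{Sets of small Hessian capacity}
This section contains the proof of Theorem \ref{theorem: capacity}. As in the theory of Wolff potentials \cite{KM94,Lab02}, we compare a function with solutions of the homogeneous equation on a chain of shrinking balls. Theorem \ref{theorem: maximal} takes the place of Harnack's inequality, and its exceptional sets form the covering. We may assume that $M$ is small, since otherwise the single set $X$ will do. Constants depend only on $(X,\omega)$.

\medbreak\noindent{\bf Step 1}: A smooth potential for $E$.
By (e) there is an open set $U\supset E$ with $\Capm(U)<M$. Take a smooth function $-1\le\phi\le0$, supported in $U$ and equal to $-1$ on $E$, and let $u_0=P(\phi)$. Then $-1\le u_0\le\phi$. By (d), $H_m(u_0)=F_0\omega^n$, where $F_0$ is bounded, vanishes off $\{u_0=\phi\}$, and is at most $1$ outside $U$. Also $\int_UF_0<M$. Integration by parts shows that $\int_X(-u_0)H_k(u_0)$ increases with $k\le m$, whence
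$$\int_X(-u_0)\le\int_X(-u_0)F_0=\int_X(-\phi)F_0<M.$$
By (g) there is a smooth $(\omega,m)$-sh function $u$ with $u_0-M\le u\le u_0$ and $H_m(u)=F\omega^n$, where $F>0$ and $\int_X|F-F_0|\le M$. Setting $\gamma=\ind_UF_0+|F-F_0|$, we have
\begin{equation}\label{eq: potential}
-2\le u\le0,\quad u\le-1\text{ on }E,\quad \int_X(-u)\le2M,\quad F\le1+\gamma,\quad\int_X\gamma\le2M.
\end{equation}

\medbreak\noindent{\bf Step 2}: Decomposition into scales.
Cover $X$ by finitely many closed coordinate cubes of side $1$, near each of which $\omega=dd^c\rho$. Let $j_0$ be the integer part of $\log_2(1/M)/(2n+1)$, which is large. Consider the closed dyadic subcubes $Q$ of side $2^{-j}$, $j\ge j_0$, and call $j$ the generation of $Q$. Let $B_Q$ be the concentric Euclidean ball of radius $r_j=2n\,2^{-j}$. Then $Q$ lies in the concentric ball of half that radius, and $B_Q\subset B_{\hat Q}$, where $\hat Q$ is the parent of $Q$.

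Let $w_Q$ be the smooth solution of $H_m^0(w_Q)=F\omega^n$ in $B_Q$ with zero boundary values. Put
$$g_Q=u+\rho-\sup_{B_Q}\rho\quad\text{if }j=j_0,\qquad g_Q=w_{\hat Q}\quad\text{if }j>j_0.$$
In both cases $g_Q\le0$ and $H_m^0(g_Q)=F\omega^n$. For $j=j_0$ we have $g_Q\ge-3$. The comparison principle (b) gives $w_Q\ge g_Q$, so that $g_Q\ge-3$ in all generations. Let $h_Q$ be the maximal function in $B_Q$ with boundary values $g_Q$. Again by (b),
$$-3\le g_Q\le h_Q\le0,\qquad h_Q+w_Q\le g_Q,\qquad w_Q\ge-C(\sup F)^{1/m}r_j^2.$$
Let $x\in E$, and let $Q_{j_0}\supset Q_{j_0+1}\supset\cdots$ be a chain of cubes containing $x$. Iterating the middle inequality, and using the last one to pass to the limit, we obtain
$$-1\ge g_{Q_{j_0}}(x)\ge\sum_{j\ge j_0}h_{Q_j}(x).$$
Since $\sum_{j\ge j_0}j^{-2}<1$, the set $E$ is covered by the sets
$$G_Q=Q\cap\{h_Q<-j^{-2}\}.$$
We discard the empty ones. The others have positive volume, as $h_Q$ is continuous.

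\medbreak\noindent{\bf Step 3}: The volume of $G_Q$.
Let $\kappa_Q$ be the average of $-h_Q$ over $B_Q$. Dilating $B_Q$ onto $\B$ and multiplying $\omega$ by $r_j^{-2}$ gives a metric with uniform bounds. Theorem \ref{theorem: maximal}, applied to $h_Q/3$, yields
\begin{equation}\label{eq: vol GQ}
\vol(G_Q)\le Cr_j^{2n}\exp\big(-c\,j^{-1}\kappa_Q^{-1/(2m+2)}\big).
\end{equation}
If $j=j_0$, then \eqref{eq: potential} and the choice of $j_0$ give $\kappa_Q\le C(r_j+Mr_j^{-2n})\le Cr_j$. If $j>j_0$, we use $h_Q\ge w_{\hat Q}$ and Lemma \ref{lem: blocki} on $B_{\hat Q}$, with $v$ the squared distance to the center. This gives
$$\kappa_Q^m\le Cr_j^{2m-2n}\int_{B_{\hat Q}}F\le C\,(r_j^{2m}+\theta_Q),\qquad\theta_Q:=r_j^{2m-2n}\int_{B_{\hat Q}}\gamma.$$

\medbreak\noindent{\bf Step 4}: Summation.
Call $Q$ \emph{light} if $j=j_0$ or $\theta_Q\le r_j^{2m}$. Then $\kappa_Q\le Cr_j$. Let $G_0$ be the union of the sets $G_Q$ over all light cubes. By \eqref{eq: vol GQ} and $m+1\le n$,
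$$\vol(G_0)\le C\sum_{j\ge j_0}\exp\big(-c\,j^{-1}2^{j/2n}\big)\le\exp(-M^{-1/N}).$$
The last inequality holds for small $M$, because $2^{j_0}\ge\frac12M^{-1/(2n+1)}$ and $N>2n(2n+1)$ (recall that $n\ge3$). Hence $L(G_0)^{-N}\le M$, unless $G_0$ is empty.

If $Q$ is not light, then $\kappa_Q^m\le C\theta_Q$. By \eqref{eq: vol GQ},
$$L(G_Q)\ge cj\qquad\text{and}\qquad L(G_Q)\ge c\,j^{-1}\kappa_Q^{-1/(2m+2)}.$$
Multiplying these gives $L(G_Q)^{-4m(m+1)}\le C\kappa_Q^m$. Since $N\ge4m(m+1)+2$, it follows that
$$(\diam G_Q)^{2n-2m}L(G_Q)^{-N}\le Cj^{-2}r_j^{2n-2m}\theta_Q=Cj^{-2}\int_{B_{\hat Q}}\gamma.$$
In each generation the balls $B_{\hat Q}$ have bounded overlap. So the sum over these cubes is at most $C\sum_jj^{-2}\int_X\gamma\le CM$. Together with $G_0$, they provide the required covering. \qed

\section{Continuous solutions}
From now on $\mu=f\omega^n$, and $u\in\EcXo$ is the solution of \eqref{eq: main}.

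\subsection{Domination by capacity}
\begin{prop}\label{prop: domination}
If $f$ satisfies \eqref{eq: orlicz} with $K=6n^2$, then for every Borel set $E$
\begin{equation}\label{eq: dom log}
\mu(E)\le C\,\Capm(E)\,\big(\log(e/\Capm(E))\big)^{-n^2},
\end{equation}
where $C=C(X,\omega,A_0)$. If $f\in L^p$ with $p>1$ and \eqref{eq: morrey} holds, then for some $C,\tau>0$
\begin{equation}\label{eq: dom power}
\mu(E)\le C\,\Capm(E)^{1+\tau}.
\end{equation}
\end{prop}
\begin{proof}
By inner regularity of $\mu$ we may assume that $E$ is compact. Let $\Capm(E)<M\le2$, and let $G$ be one of the sets given by Theorem \ref{theorem: capacity}. Write $r=\diam G$, $V=\vol(G)$ and $L=L(G)$. As $V\le Cr^{2n}$, we have $V^{1-1/n}\le Cr^{2n-2m}$. Hence
$$V\le Cr^{2n-2m}L^{-N}\le CM,\qquad L\ge c\log(e/M).$$
Under \eqref{eq: orlicz}, split $G$ according to whether $f\le V^{-1/2n}$ or not. This gives
$$\mu(G)\le V^{1-1/2n}+CL^{-K}r^{2n-2m}\le Cr^{2n-2m}L^{-N}\big(\log(e/M)\big)^{N-K}.$$
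In the second case, $\mu(G)\le Cr^{2n-2m+\vep}$ and $\mu(G)\le\|f\|_pV^{1-1/p}$. A weighted geometric mean of the two bounds gives, for some $\tau>0$,
$$\mu(G)\le Cr^{2n-2m}V^{2\tau}\le Cr^{2n-2m}L^{-N}M^\tau.$$
In both cases, sum over the covering and let $M$ decrease to $\Capm(E)$.
\end{proof}

We now run Ko{\l}odziej's iteration \cite{Kol98} in the form that we need.

\begin{lem}\label{lem: iteration}
Assume \eqref{eq: dom log} and put $t_k=C_1k^{-n^2/m}$, or assume \eqref{eq: dom power} and put $t_k=C_1e^{-k\tau/(m+m\tau)}$. There are $C_1$ and $k_0$, depending only on the constants in the assumed inequality, with the following property. If $\psi$ is $(\omega,m)$-sh, $\osc\psi\le D$, $k\ge k_0$ and $\mu(u<\psi-s)\le e^{-k}$, then
$$\psi-u\le s+(1+D)\sum_{j\ge k}t_j\qquad\text{on }X.$$
\end{lem}
\begin{proof}
Adding the same constant to $u$ and $\psi$, we may assume $-D\le\psi\le0$. Put $E(s)=\{u<\psi-s\}$. Let $0<t\le1$, let $-1\le v\le0$ be $(\omega,m)$-sh, and set $\phi=(1-t)\psi+tv-s-tD$. Then
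$$E(s+(1+D)t)\subset\{u<\phi\}\subset E(s),\qquad H_m(\phi)\ge t^mH_m(v).$$
By (e),
\begin{equation}\label{eq: cap sublevel}
t^m\,\Capm\big(E(s+(1+D)t)\big)\le\mu(E(s)).
\end{equation}
Suppose $\mu(E(s))\le e^{-k}$, and take $t=t_k$. Given $C_1\ge1$, for large $k$ we have $t_k\le1$ and $t_k^{-m}e^{-k}\le e^{-k/2}$ in the first case, and $t_k\le1$ in the second. In either case the assumed inequality gives
$$\mu\big(E(s+(1+D)t_k)\big)\le CC_1^{-m}e^{-k}.$$
This is at most $e^{-k-1}$ if $C_1$ is large. By induction $\mu(E(s'))=0$, where $s'=s+(1+D)\sum_{j\ge k}t_j$. By \eqref{eq: cap sublevel}, $E(s'')$ has zero capacity, hence zero volume, for every $s''>s'$. So $u\ge\psi-s'$ almost everywhere. As both functions are $\omega$-subharmonic, this holds everywhere.
\end{proof}

\subsection{Necessary conditions}
\begin{prop}\label{prop: necessary}
If $u$ is bounded, then $\mu(B(x,r))\le Cr^{2n-2m}$, and
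\begin{equation}\label{eq: riesz}
\int_Xd(x,y)^{2m-2n}\,d\mu(y)<\infty\qquad\text{for every }x\in X.
\end{equation}
If $u$ is H\"older continuous, then \eqref{eq: morrey} holds.
\end{prop}
\begin{proof}
By (c), Lemma \ref{lem: blocki} remains valid for $v=u+\rho$ on a coordinate ball. Taking $w=|z|^2-4r^2$ on $\B_{2r}$ gives
$$\mu(\B_r)\le Cr^{2n-2m}\big(\osc_{\overline\B_{2r}}(u+\rho)\big)^m.$$
This proves the first and the last assertion.

For \eqref{eq: riesz}, use coordinates centered at $x$ with $\omega=dd^c|z|^2+O(|z|)$. Put $a=n/m-1$, and choose $b>0$ with $a-1/2<b<a$. The Euclidean eigenvalues of $dd^c(-|z|^{-2b})$ are $b|z|^{-2b-2}(1,\dots,1,-b)$. The vector $(1,\dots,1,-b)$ lies in $\Gamma_m$, and $(1,\dots,1,-a)$ lies in $\overline\Gamma_m$. Let $G=-|z|^{-2a}-|z|^{-2b}$. Passing from the Euclidean metric to $\omega$ changes the eigenvalues of $dd^cG$ by $O(|z|^{-2a-1})=o(|z|^{-2b-2})$. Hence $G$ is $m$-sh for $\omega$ near a small punctured ball $\overline\B_r\setminus\{0\}$. Let $w_k$ be a regularized maximum of $G-G|_{\partial\B_r}$ and $-k$. By Stokes' theorem, $\int_{\B_r}H_m^0(w_k)$ does not depend on $k$ for large $k$. Lemma \ref{lem: blocki} then bounds $\int(-w_k)^md\mu$ uniformly in $k$. Since $2am=2n-2m$, Fatou's lemma gives \eqref{eq: riesz}.
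\end{proof}

\subsection{Proof of Theorem \ref{theorem: continuous}}
Assume \eqref{eq: orlicz}, and normalize $\sup_Xu=0$. Proposition \ref{prop: domination} allows us to use Lemma \ref{lem: iteration}, and $\sum t_j<\infty$ because $n^2>m$. By (f) and \eqref{eq: dom log} there is $s=s(X,\omega,A_0)$ with $\mu(u<-s)\le e^{-k_0}$. The lemma with $\psi=0$ now bounds $u$ from below.

Next let $\psi_i$ be smooth $(\omega,m)$-sh functions decreasing to $u$. Their oscillations are uniformly bounded, and $\mu(u<\psi_i-s)\to0$ for each $s>0$. The lemma gives $\limsup_i\sup_X(\psi_i-u)\le s$. So the convergence is uniform and $u$ is continuous. The converse is part of Proposition \ref{prop: necessary}. \qed

\begin{exa}\label{exa: log}
{\rm The exponent $K$ cannot be replaced by $m$, on any $X$. Let $\phi\le-1$ be $\omega$-plurisubharmonic, smooth off one point, and equal to $c\log|z|+c'$ near it, with $c>0$. Then $u=-\log(-\phi)$ is unbounded and belongs to $\EcXo$, by \cite[Section 5]{LN15}. Near the pole its density satisfies $f\le C|z|^{-2m}\big|\log|z|\big|^{-m}$. Hence $f\log^m(e+f)\le C|z|^{-2m}$, and \eqref{eq: orlicz} holds with $K=m$.}
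\end{exa}

\section{H\"older continuous solutions}
The passage from a stability estimate to H\"older continuity follows the scheme of \cite{Kol08,DDG14}. It requires a regularization with a controlled loss of positivity, for which we use the heat flow. Under nonnegative bisectional curvature this flow preserves plurisubharmonicity \cite{NT03}. In general there is a loss, but it is a time derivative, so it telescopes when we average over many scales.

\subsection{Regularization by the heat flow}
For a continuous $(\omega,m)$-sh function $u$, put $u_t=e^{t\Delta}u+nt$.

\begin{lem}\label{lem: heat}
There are $C_0,t_0>0$, depending only on $(X,\omega)$, such that for $0<t\le t_0$ one has $\partial_tu_t\ge0$ and the form $(1+C_0t\,\partial_tu_t)\,\omega+dd^cu_t$ is $m$-positive.
\end{lem}
\begin{proof}
By (c) and Dini's theorem we may assume that $u$ is smooth. Put $\alpha=\omega+dd^cu_t$. Its trace $\tr\alpha=\partial_tu_t$ solves the heat equation, so it stays nonnegative. The Hodge Laplacian commutes with $dd^c$ and annihilates $\omega$. By the Weitzenb\"ock formula,
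$$(\partial_t-\Delta)\alpha=\Rc(\alpha).$$
Here $\Delta$ denotes the connection Laplacian, normalized as on functions, and $\Rc$ is a linear curvature term with $\Rc(\omega)=0$. The form $\beta=\alpha+C_0t(\tr\alpha)\omega$ therefore satisfies
$$(\partial_t-\Delta)\beta=\Rc(\beta)+\frac{C_0}{1+nC_0t}(\tr\beta)\,\omega.$$
Choose $C_0>0$ with $|\Rc(\beta)|\le\frac12C_0|\beta|$ for all $\beta$, and let $t_0=1/(nC_0)$. On $\overline\Gamma_m$ we have $|\beta|\le\tr\beta$, so the right-hand side is semipositive there for $t\le t_0$. Thus the associated ordinary differential equation preserves $\overline\Gamma_m$. This cone is closed, convex and invariant under parallel transport. By Hamilton's maximum principle \cite[Section 4]{Ham86}, $\beta$ remains in it.
\end{proof}

\subsection{Proof of Theorem \ref{theorem: holder}}
Necessity was proved in Proposition \ref{prop: necessary}. Assume \eqref{eq: morrey}. Then \eqref{eq: dom power} holds. It implies \eqref{eq: dom log}, so $u$ is continuous by the proof of Theorem \ref{theorem: continuous}. Normalize $\min u=0$, and put $D=\max u+nt_0$.

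Let $0\le\psi\le D$ be $(\omega,m)$-sh, and let $\delta=\int_X(\psi-u)^+$. By the inequalities of H\"older and Chebyshev, $\mu(u<\psi-\delta^{1/2})\le\|f\|_p\,\delta^{(1-1/p)/2}$. Lemma \ref{lem: iteration} then provides $C,a>0$, independent of $\psi$, such that
\begin{equation}\label{eq: stability}
\sup_X(\psi-u)\le C\Big(\int_X(\psi-u)^+\Big)^{a}.
\end{equation}

Put $\Omega(t)=\sup_X(u_t-u)$. For $B>1$ and $Bt\le t_0$ consider
$$\psi=\frac1{\log B}\int_t^{Bt}u_s\,\frac{ds}{s},\qquad 0\le u\le u_t\le\psi\le u_{Bt}\le D.$$
Averaging the forms in Lemma \ref{lem: heat} shows that
$$\Big(1+C_0\frac{u_{Bt}-u_t}{\log B}\Big)\omega+dd^c\psi$$
is $m$-positive. Hence $\psi/(1+\eta)$ is $(\omega,m)$-sh, where $\eta=C_0\Omega(Bt)/\log B$. Moreover
$$\int_X\Big(\frac{\psi}{1+\eta}-u\Big)^+\le\int_X(u_{Bt}-u)=nBt.$$
Since $\psi/(1+\eta)\ge u_t-\eta D$, the estimate \eqref{eq: stability} gives
$$\Omega(t)\le\frac{C_0D}{\log B}\,\Omega(Bt)+C(Bt)^a.$$
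Fix $B$ so that the first coefficient is at most $1/2$. Choose $0<\theta<\min(a,1/2)$ with $B^\theta<2$. Iteration yields $\Omega(t)\le Ct^\theta$.

Finally $u_{2t}-u_t=e^{t\Delta}(u_t-u)$, so the gradient estimate for the heat semigroup gives $|\nabla(u_{2t}-u_t)|\le Ct^{\theta-1/2}$. Summing over dyadic times, we get $|\nabla u_t|\le Ct^{\theta-1/2}$. Therefore
$$|u(x)-u(y)|\le Ct^\theta+Ct^{\theta-1/2}d(x,y).$$
For nearby points take $t=d(x,y)^2$. This shows that $u\in\Cc^{2\theta}(X)$. \qed

\subsection{Densities with plurisubharmonic singularities}
\begin{cor}\label{cor: klt}
Let $f=e^{-\psi}$, where $\psi$ is quasi-plurisubharmonic. The following are equivalent:
\begin{enumerate}[(i)]
\item the solution of \eqref{eq: main} is bounded;
\item the solution is H\"older continuous;
\item $d(x,\cdot)^{2m-2n}e^{-\psi}$ is integrable for every $x\in X$.
\end{enumerate}
\end{cor}
\begin{proof}
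Clearly (ii) implies (i), and (i) implies (iii) by Proposition \ref{prop: necessary}. Assume (iii), and work in a chart near $x$. For large $C$ the functions
$$\phi_y=\psi+C|z|^2+(2n-2m)\log|z-y|$$
are plurisubharmonic, and they depend continuously on $y$ in $L^1_{\rm loc}$. By the openness theorem \cite{Ber13}, $e^{-p'\phi_x}$ is integrable near $x$ for some $p'>1$. Fix $1<p<p'$. By the semicontinuity theorem of Demailly and Koll\'ar \cite[Theorem 0.2]{DeK01}, the integrals of $e^{-p\phi_y}$ over a fixed neighborhood of $x$ are bounded for $y$ close to $x$. As $\psi$ is bounded above, it follows that $f\in L^p$ near $x$, and that $\mu(B(y,r))\le Cr^{p(2n-2m)}$ for such $y$ and small $r$. By compactness of $X$, Theorem \ref{theorem: holder} applies.
\end{proof}

For instance, let $f$ be a smooth positive multiple of $\prod_i|s_i|^{-2a_i}$, where the divisors $D_i=\{s_i=0\}$ have simple normal crossings and $0\le a_i<1$. The solution is bounded exactly when $\sum_{D_i\ni x}a_i<m$ at every point $x$. The $L^p$ theory requires $a_i<m/n$ for all $i$.

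\subsection*{Concluding remarks}
Theorem \ref{theorem: maximal} gives a short proof of the Liouville theorem of \cite{DK17}, with continuity in place of the gradient bound. Let $h$ be bounded, continuous and maximal on flat $\C^n$, with $\sup h=0$. The averages $\kappa_R$ of $-h$ over $\B_R$ tend to $0$. Applying (i) to $h(R\,\cdot)$ and scaling back, we find $dd^ch\ge-\nu_R\omega$ on $\B_r$ with $\int_{\B_r}\nu_R^{m+1}\le C\kappa_Rr^{2n-2m-2}$. So $h$ is plurisubharmonic, hence constant.

Several questions remain open. We have not tried to optimize $K=6n^2$, and Example \ref{exa: log} leaves open whether every $K>m$ suffices. We do not know whether Theorem \ref{theorem: maximal}(ii) has a version involving only the $L^1$ norm of $h$, as in Skoda's theorem. Finally, Theorems \ref{theorem: continuous} and \ref{theorem: holder} concern absolutely continuous measures. It is natural to ask whether an arbitrary measure has a H\"older continuous Hessian potential as soon as it satisfies the ball condition \eqref{eq: morrey} and has a H\"older continuous Monge--Amp\`ere potential.

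\begin{thebibliography}{HMW10}
\bibitem[Ber13]{Ber13} B. Berndtsson, \emph{The openness conjecture for plurisubharmonic functions}, arXiv:1305.5781.
\bibitem[Bl93]{Bl93} Z. B{\l}ocki, \emph{Estimates for the complex Monge--Amp\`ere operator}, Bull. Polish Acad. Sci. Math. 41 (1993), 151--157.
\bibitem[Bl05]{Bl05} Z. B{\l}ocki, \emph{Weak solutions to the complex Hessian equation}, Ann. Inst. Fourier 55 (2005), 1735--1756.
\bibitem[CZ20]{CZ20} M. Charabati, A. Zeriahi, \emph{The continuous subsolution problem for complex Hessian equations}, arXiv:2007.10194.
\bibitem[CX22]{CX22} J. Cheng, Y. Xu, \emph{Regularization of $m$-subharmonic functions and H\"older continuity}, preprint, 2022.
\bibitem[CP22]{CP22} T. C. Collins, S. Picard, \emph{The Dirichlet problem for the $k$-Hessian equation on a complex manifold}, Amer. J. Math. 144 (2022), 1641--1680.
\bibitem[DDG14]{DDG14} J.-P. Demailly, S. Dinew, V. Guedj, H. H. Pham, S. Ko{\l}odziej, A. Zeriahi, \emph{H\"older continuous solutions to Monge--Amp\`ere equations}, J. Eur. Math. Soc. 16 (2014), 619--647.
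\bibitem[DeK01]{DeK01} J.-P. Demailly, J. Koll\'ar, \emph{Semi-continuity of complex singularity exponents and K\"ahler--Einstein metrics on Fano orbifolds}, Ann. Sci. \'Ecole Norm. Sup. 34 (2001), 525--556.
\bibitem[DK14]{DK14} S. Dinew, S. Ko{\l}odziej, \emph{A priori estimates for complex Hessian equations}, Anal. PDE 7 (2014), 227--244.
\bibitem[DK17]{DK17} S. Dinew, S. Ko{\l}odziej, \emph{Liouville and Calabi--Yau type theorems for complex Hessian equations}, Amer. J. Math. 139 (2017), 403--415.
\bibitem[DL15]{DL15} S. Dinew, C. H. Lu, \emph{Mixed Hessian inequalities and uniqueness in the class $\EcXo$}, Math. Z. 279 (2015), 753--766.
\bibitem[GN18]{GN18} D. Gu, N. C. Nguyen, \emph{The Dirichlet problem for a complex Hessian equation on compact Hermitian manifolds with boundary}, Ann. Sc. Norm. Super. Pisa Cl. Sci. 18 (2018), 1189--1248.
\bibitem[GPT23]{GPT23} B. Guo, D. H. Phong, F. Tong, \emph{On $L^\infty$ estimates for complex Monge--Amp\`ere equations}, Ann. of Math. 198 (2023), 393--418.
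\bibitem[Ham86]{Ham86} R. S. Hamilton, \emph{Four-manifolds with positive curvature operator}, J. Differential Geom. 24 (1986), 153--179.
\bibitem[HMW10]{HMW10} Z. Hou, X.-N. Ma, D. Wu, \emph{A second order estimate for complex Hessian equations on a compact K\"ahler manifold}, Math. Res. Lett. 17 (2010), 547--561.
\bibitem[KM94]{KM94} T. Kilpel\"ainen, J. Mal\'y, \emph{The Wiener test and potential estimates for quasilinear elliptic equations}, Acta Math. 172 (1994), 137--161.
\bibitem[Kol98]{Kol98} S. Ko{\l}odziej, \emph{The complex Monge--Amp\`ere equation}, Acta Math. 180 (1998), 69--117.
\bibitem[Kol08]{Kol08} S. Ko{\l}odziej, \emph{H\"older continuity of solutions to the complex Monge--Amp\`ere equation with the right-hand side in $L^p$: the case of compact K\"ahler manifolds}, Math. Ann. 342 (2008), 379--386.
\bibitem[Lab02]{Lab02} D. A. Labutin, \emph{Potential estimates for a class of fully nonlinear elliptic equations}, Duke Math. J. 111 (2002), 1--49.
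\bibitem[Lu13]{Lu13} C. H. Lu, \emph{Solutions to degenerate complex Hessian equations}, J. Math. Pures Appl. 100 (2013), 785--805.
\bibitem[LN15]{LN15} C. H. Lu, V.-D. Nguyen, \emph{Degenerate complex Hessian equations on compact K\"ahler manifolds}, Indiana Univ. Math. J. 64 (2015), 1721--1745.
\bibitem[NT03]{NT03} L. Ni, L.-F. Tam, \emph{Plurisubharmonic functions and the structure of complete K\"ahler manifolds with nonnegative curvature}, J. Differential Geom. 64 (2003), 457--524.
\bibitem[OI26]{OI26} \emph{Optimal integrability of $m$-subharmonic functions, complex Hessian equations and applications}, arXiv:2612.11316.
\bibitem[Pl13]{Pl13} S. Pli\'s, \emph{The smoothing of $m$-subharmonic functions}, arXiv:1312.1906.
\bibitem[Rei73]{Rei73} R. C. Reilly, \emph{On the Hessian of a function and the curvatures of its graph}, Michigan Math. J. 20 (1973), 373--383.
\end{thebibliography}

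\end{document}
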